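# Association schemes of small valency come from groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every association scheme with valencies at most $k$ becomes schurian after contracting blocks of size at most $2^{O(\log^3k)}$. The resulting quotient is determined by the intersection numbers of the original scheme. In particular, every primitive scheme whose degree exceeds this bound is schurian and separable. For two-valenced schemes we obtain a polynomial bound: a scheme with valencies $1$ and $k$ is schurian and separable whenever its thin radical has index at least $8k^4$. Every $k$-equivalenced scheme of degree at least $8k^4$ is therefore the scheme of a Frobenius group. The proofs do not use the classification of finite simple groups.

## 1. Introduction

Schemes in this paper are finite and need not be commutative. We call their basis relations *colours*. A scheme is *schurian* if its colours are the orbitals of a permutation group. It is *separable* if every algebraic isomorphism to another scheme is induced by a bijection of points. Deciding when these properties hold is a basic problem of the subject. We study it when the degree $n$ is large compared with the largest valency $k$.

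### Known results

The *index* of a scheme is $n$ divided by the number of its *thin* colours, those of valency $1$. A scheme is *$k$-equivalenced* if all non-diagonal colours have valency $k$. A point *distinguishes* $x$ from $x'$ if it is joined to them by different colours. The *indistinguishing number* $c$ is the largest number of points that fail to distinguish two distinct points.

* Primitive schemes with $k=2$ are schurian [W]. Muzychuk and Ponomarenko [MP2] proved that any non-schurian or non-separable scheme with $k=2$ has index $4$ or $7$.
* Pseudocyclic schemes are the $k$-equivalenced schemes with $c=k-1$. They are schurian and separable when $n$ is large in terms of $k$ [MP1], and a bound of order $k^3$ suffices [CP1].
* General $k$-equivalenced schemes were known to come from Frobenius groups for $2\le k\le4$; see [Mo] and the discussion in [CHPV].
* Hirasaka, Kim and Ponomarenko [HKP] proved that a two-valenced scheme is schurian and separable if it satisfies a saturation condition and a Desargues condition.
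* Ponomarenko [P, Theorem 5.1] proved separability for every coherent configuration with $n>3ck(k-1)$.

For general $k$, these results all require additional information about the intersection numbers. We remove this requirement.

### New results

A *parabolic* is an equivalence relation $e$ that is a union of colours. Its classes, called *blocks*, have a common size $n_e$. They are the points of the quotient scheme $\mathcal X/e$. A scheme is *primitive* if its only parabolics are equality and the universal relation.

Some quotient is unavoidable in a general theorem. Indeed, the tensor product of a fixed non-schurian scheme with the regular scheme of a large group is non-schurian and has bounded valencies.

**Definition.** A scheme $\mathcal X$ is *schurian and separable modulo $e$* if the following holds. Let $\varphi:\mathcal X\to\mathcal X'$ be an algebraic isomorphism, $s$ a colour, $(a,z)\in s$ and $(a',z')\in\varphi(s)$. Then some isomorphism $\mathcal X/e\to\mathcal X'/\varphi(e)$ acts on colours as $\varphi$ does and sends the blocks of $a,z$ to those of $a',z'$.

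Taking $\varphi$ to be the identity shows that $\mathcal X/e$ is then schurian. When $e$ is equality, the definition says exactly that $\mathcal X$ is schurian and separable. For $k\ge2$ put
$$f(k)=2^{450(\log_2k)^3}.$$

**Theorem A.** *Every scheme with valencies at most $k$ is schurian and separable modulo a parabolic whose blocks have size at most $f(k)$.*

**Corollary B.**

1. *Let $\mathcal X$ have degree $n$ and valencies at most $k$. Suppose that $\mathcal X$ is primitive and $n>f(k)$, or that every prime divisor of $n$ exceeds $f(k)$. Then $\mathcal X$ is schurian and separable, and $\operatorname{Aut}\mathcal X$ has a base of size at most $2$.*
2. *For every $K\ge1$, all but finitely many primitive schemes of rank at least $n/K$ are schurian and separable.*

In the two-valenced setting of [HKP], no quotient is needed and the bound is polynomial.

**Theorem C.** *Let $k\ge2$. Every scheme with valencies in $\{1,k\}$ and index at least $8k^4$ is schurian and separable. Every $k$-equivalenced scheme of degree at least $8k^4$ is the scheme of a Frobenius group.*

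Thus the bounded index of exceptions found in [MP2] for $k=2$ persists for every $k$. The exponent $4$ cannot be lowered below $2$. A non-Desarguesian affine plane of order $k+1$ gives a non-schurian $k$-equivalenced scheme of degree $(k+1)^2$ [MP1].

One of our lemmas also gives the following.

**Theorem D.** *In a primitive scheme of degree $n\ge2$ and largest valency $k$, we have $c\le n\log k/\log n$. If $k\le n/2$, the automorphism group has order $\exp(O(\log^3n))$.*

For comparison, the general bound of Sun and Wilmes [SW] for non-exceptional primitive schemes is $\exp(O(n^{1/3}\log^{7/3}n))$.

### Method and sources

Section 3 shows that a Desargues condition holding only on average already produces exact isomorphisms. It combines the auxiliary-point arguments of [MP1, HKP, P] with self-correction in the spirit of [BLR].

Section 4 shows that the averaged condition always holds modulo a small parabolic, found by maximizing an entropy functional. The models for this step are Ball's convolution argument for Brascamp–Lieb inequalities, used on finite groups in [BJ], and the entropy minimization in [GGMT].

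Section 5 bounds the remaining ambiguity by heat-flow monotonicity, a technique from [CLL, BCCT]. Section 7 replaces Sections 4 and 5 by a positivity argument in the two-valenced case.

## 2. Preliminaries

See [CP2] for standard facts about schemes. Let $\mathcal X$ be a scheme on $\Omega$, with $|\Omega|=n$ and valencies at most $k\ge2$. Write $r(x,y)$ for the colour of $(x,y)$ and $s^*$ for the transpose of $s$. Put $xs=\{y:r(x,y)=s\}$ and $n_s=|xs|=n_{s^*}$. We use coherence in the following form.

**(C)** *For any function $\phi$ of two colours, $\sum_z\phi(r(x,z),r(z,y))$ is determined by $r(x,y)$ and the intersection numbers.*

Given an algebraic isomorphism to a scheme $\mathcal X'$ on $\Omega'$, we identify corresponding colours and parabolics. A tuple $(x_i')$ *matches* $(x_i)$ if $r(x_i',x_j')=r(x_i,x_j)$ for all $i,j$. Repeated points are allowed. Equality of intersection numbers gives:

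**(E)** *If $(a',b')$ matches $(a,b)$, there is a bijection $g:\Omega\to\Omega'$ such that $(a',b',gy)$ matches $(a,b,y)$ for every $y$.*

**Colours modulo a parabolic.** Let $e$ be a parabolic, and write $ye$ for the block of $y$. The colour of $(xe,ye)$ in $\mathcal X/e$ is the set of colours meeting $xe\times ye$. We also need the one-sided version
$$\rho(x,y)=\{r(x,z):z\in ye\}.$$
Both sets are determined by $r(x,y)$ and the intersection numbers. Hence
$$\rho(x,y)=\rho(x_1,y_1)\iff r(x,y)=r(x_1,z)\text{ for some }z\in y_1e.\tag{1}$$
Fix a value $V$ of $\rho$. By (1), for a given $x$ at most $k$ blocks $ye$ satisfy $\rho(x,y)=V$. For a given $y$, at most $kn_e$ points $x$ do so.

**Equitable partitions.** Let $\mathcal A$ be the real algebra spanned by the adjacency matrices $A_s$. A partition $\pi$ of $\Omega$ is *equitable* if, for each colour $s$ and cell $C$, the number $|xs\cap C|$ depends only on the cell of $x$. Each colour is then biregular between any two cells. The matrix $P_\pi$ that averages over cells commutes with $\mathcal A$, since its range is $\mathcal A$-invariant and $\mathcal A$ is closed under transposition.

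For fixed $y$, the level sets of $x\mapsto\rho(x,y)$ form an equitable partition. To see this, note that by (C) the number $|xs\cap C|$ is determined by $r(x,y)$. The partition does not change when $y$ moves within its block, so (1) shows that the number is determined by $\rho(x,y)$.

When $e$ is equality, we write $[x]_y$ for the cell of $x$ in this partition and $P_y$ for its averaging matrix.

**Entropy.** We write $\log=\log_2$ and $\ell=\log k\ge1$. Entropy $H$, mutual information $I$ and relative entropy $D$ are measured in bits. Distributions are row vectors. The letter $\gamma$ denotes a uniformly random point, independent of all other random points.

## 3. A Desargues theorem on average

Call a parabolic $e$ *$\delta$-resolved* if
$$H\big(Xe\mid\gamma,\rho(\gamma,X)\big)\le\delta$$
for every random point $X$ whose values lie in at most $k^2$ blocks.

For $0<p\le1$, let $e[p]$ be the equivalence relation generated by the pairs $(x,x')$ with
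$$\Pr[\rho(x,\gamma)=\rho(x',\gamma)]\ge p.$$
By (C), these pairs form a symmetric union of colours, determined by $e$ and the intersection numbers. So $e[p]$ is a parabolic.

**Proposition 3.1.** *If $e$ is $\delta$-resolved and $\delta<1/8$, then $\mathcal X$ is schurian and separable modulo $e[1-8\delta]$.*

We first define a quantity that measures how well the colours along two paths $x,a,y$ and $x,b,y$ determine $\rho(x,y)$.

Let $u,u_1$ be colours and let $V,V_1,Z$ be values of $\rho$. Put
$$w(u,V,Z)=|\{a\in xu:\rho(a,z)=V\}|,\qquad\text{where }\rho(x,z)=Z.$$
By (C) this count is determined by $r(x,z)$, and it does not change when $z$ moves within its block. So $w$ is well defined, by (1). Next put
$$\Sigma(u,V,u_1,V_1)=\sum_{ze:\ \rho(b,z)=V_1}w(u,V,\rho(x,z)),\qquad\text{where }r(x,b)=u_1.$$
The sum runs over blocks and is well defined by (C). Algebraically isomorphic schemes have the same functions $w$ and $\Sigma$. Finally, set
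$$\lambda(x,a,b,y)=\log\frac{\Sigma\big(r(x,a),\rho(a,y),r(x,b),\rho(b,y)\big)}{w\big(r(x,a),\rho(a,y),\rho(x,y)\big)},\qquad\beta(x;a,b)=\frac1n\sum_y\lambda(x,a,b,y).$$
The denominator is positive and is one of the terms of the numerator. Thus $\lambda\ge0$.

**Lemma 3.2.** *Matching triples have the same value of $\beta$. If $e$ is $\delta$-resolved, then $\mathbb E\,\beta(x;a,\gamma)\le\delta$ for all $x,a$.*

*Proof.* For the first statement, apply (C) separately to the logarithms of the numerator and the denominator.

By this and (C), $\mathbb E\,\beta(x;a,\gamma)$ depends only on $u=r(x,a)$. We may therefore take $a$ uniformly at random in $xu$. Let $y$ be an independent uniform point, and condition on $\rho(a,y)=V$.

The conditional probability that $y$ lies in a block $ze$ is proportional to $w(u,V,\rho(x,z))$. It is positive for at most $k^2$ blocks. Consequently, $2^{-\lambda(x,a,\gamma,y)}$ is the conditional probability of the block $ye$ given $\gamma$ and $\rho(\gamma,y)$. The conditional mean of $\lambda$ is thus $H(ye\mid\gamma,\rho(\gamma,y))$, computed under this conditioning, and is at most $\delta$. Average over $V$. ∎

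Let $\mathcal X'$ be algebraically isomorphic to $\mathcal X$, and let $g:\Omega\to\Omega'$ be any bijection. For $x\in\Omega$ and $x'\in\Omega'$, define the set of errors
$$B(x,x')=\{y:\rho(x,y)\ne\rho(x',gy)\}.$$

**Lemma 3.3.** *If $(x',a',b')$ matches $(x,a,b)$, then*
$$\big|B(x,x')\setminus\big(B(a,a')\cup B(b,b')\big)\big|\le n\,\beta(x;a,b).$$

*Proof.* Let $y$ belong to the set on the left, and put $u=r(x,a)$. Write
$$V=\rho(a,y)=\rho(a',gy),\qquad V_1=\rho(b,y)=\rho(b',gy).$$
The values $Z=\rho(x,y)$ and $Z'=\rho(x',gy)$ are different. The quantities $\lambda=\lambda(x,a,b,y)$ and $\lambda'=\lambda(x',a',b',gy)$ have the same numerator $\Sigma$.

By (E), some $z\in\Omega$ satisfies $\rho(b,z)=V_1$ and $\rho(x,z)=Z'$. The blocks $ye$ and $ze$ are distinct, so
$$\Sigma\ge w(u,V,Z)+w(u,V,Z')\ge2\sqrt{w(u,V,Z)\,w(u,V,Z')}.$$
Hence $\lambda+\lambda'\ge2$. On the other hand, $\lambda+\lambda'$ is nonnegative for every $y\in\Omega$, and its sum over $\Omega$ is $2n\beta(x;a,b)$ by Lemma 3.2. ∎

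*Proof of Proposition 3.1.* Let $(a',z')$ match $(a,z)$. By Lemma 3.2 and averaging over $b$, there is a point $b$ with
$$\beta(z;a,b)+\mathbb E\,\beta(\gamma;a,b)\le2\delta.$$
Choose $b'$ so that $(a',z',b')$ matches $(a,z,b)$. Let $g$ be given by (E) for $(a,b)$ and $(a',b')$. Then $B(a,a')$ and $B(b,b')$ are empty.

Call $x'$ an *image* of $x$ if $|B(x,x')|\le4\delta n$. Clearly $a'$ is an image of $a$. By Lemma 3.3, $z'$ is an image of $z$.

We claim that any two points $x_1,x_2$ have images $x_1',x_2'$ with $r(x_1',x_2')=r(x_1,x_2)$. By averaging, there is a point $d$ with
$$\beta(d;a,b)+\beta(x_1;a,d)+\beta(x_2;x_1,d)\le4\delta.$$
Put $d'=gd$. Choose $x_1'$ so that $(x_1',a',d')$ matches $(x_1,a,d)$. Then choose $x_2'$ so that $(x_2',x_1',d')$ matches $(x_2,x_1,d)$. Three applications of Lemma 3.3 give
$$|B(d,d')\cup B(x_1,x_1')\cup B(x_2,x_2')|\le4\delta n,$$
which proves the claim.

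If $x'$ and $x''$ are images of the same point, then $\rho(x',y')=\rho(x'',y')$ for at least $(1-8\delta)n$ points $y'\in\Omega'$. So all images of $x$ lie in a single block $\theta(x)$ of $\tilde e=e[1-8\delta]$ in $\Omega'$.

By the claim, $(\theta(x_1),\theta(x_2))$ has the same quotient colour as $(x_1\tilde e,x_2\tilde e)$. In particular, $\theta(x_1)=\theta(x_2)$ if and only if $x_1\tilde e=x_2\tilde e$. The two quotients have the same size, so $\theta$ induces a colour-preserving bijection between them. It sends the blocks of $a,z$ to those of $a',z'$. ∎

## 4. Finding a resolved parabolic

**Proposition 4.1.** *For every $\varepsilon>0$ there is a parabolic $e$ with $\log n_e\le\ell/\varepsilon$ such that every random point $X$ satisfies*
$$H\big(Xe\mid\gamma,\rho(\gamma,X)\big)\le7\varepsilon\ell\,H(Xe).$$

For a distribution $\mu$ on $\Omega$ and a random point $X$ with law $\mu$, put
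$$\kappa(\mu)=H\big(X\mid\gamma,r(\gamma,X)\big)=\mathbb E\sum_x\mu(x)\log\frac{\mu([x]_\gamma)}{\mu(x)}.$$
The function $\kappa$ is continuous, and $0\le\kappa\le\ell$. We write $\Phi_a$ for row $a$ of a matrix $\Phi$. Every distribution that is constant on the cells $[x]_a$ is row $a$ of a stochastic matrix in $\mathcal A$.

**Lemma 4.2.** *If $\Phi\in\mathcal A$ is stochastic, then $H(\Phi_a)$ and $\kappa(\Phi_a)$ do not depend on $a$. Moreover, $\kappa(\mu)\le\kappa(\mu P_a)$ for every distribution $\mu$ and every point $a$.*

*Proof.* Let $\nu=\Phi_a$. By (C), $\nu([x]_y)$ is determined by $r(a,y)$ and $r(y,x)$. By (C) again, the function
$$\tau(x)=\mathbb E\log\frac{\nu([x]_\gamma)}{\nu(x)},\qquad x\in\operatorname{supp}\nu,$$
is determined by $r(a,x)$. So $\kappa(\nu)=\sum_x\nu(x)\tau(x)$ does not depend on $a$. The same is clear for $H(\nu)$.

Now take $\nu=\mu P_a$, whose support contains that of $\mu$. Gibbs' inequality in each cell $[x]_\gamma$ gives $\kappa(\mu)\le\sum_x\mu(x)\tau(x)$. Since $\tau$ is constant on each cell $[x]_a$, this sum equals $\sum_x\nu(x)\tau(x)=\kappa(\nu)$. ∎

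We denote the common values in Lemma 4.2 by $H(\Phi)$ and $\kappa(\Phi)$. The next lemma is a form of the logarithmic Sobolev inequality for a complete graph.

**Lemma 4.3.** *Let $\nu,\xi$ be distributions with $\xi P_a=\xi$. Then*
$$H(\nu P_a)-H(\nu)\le6\ell\,D(\xi\|\nu).$$

*Proof.* For $v\ge0$ we have
$$2v^2\ln v-v^2+1\le\big(2+2\max(\ln v,0)\big)(v-1)^2.\tag{2}$$
For $v\le1$, the bound $\ln v\le2(v-1)/(v+1)$ shows that the right side exceeds the left by at least $(1-v)^3/(1+v)$. For $v\ge1$, the bound $\ln v\le(v^2-1)/(2v)$ shows that it does so by at least $(v-1)^3/v$.

Put $\omega=\nu P_a$. Then $\nu\le k\omega$ and $H(\omega)-H(\nu)=D(\nu\|\omega)$. Apply (2) with $v=\sqrt{\nu(x)/\omega(x)}$, multiply by $\omega(x)$, and sum over the support of $\omega$. This gives
$$(\ln2)\,D(\nu\|\omega)\le(2+\ln k)\,\|\sqrt\nu-\sqrt\omega\|_2^2.$$

On a cell, let $m_1\le m_2$ be the mean and the quadratic mean of $\sqrt\nu$. There $\sqrt\omega=m_2$. The mean of $(\sqrt\nu-m_2)^2$ is $2m_2(m_2-m_1)\le2(m_2^2-m_1^2)$, and the last expression is twice the variance of $\sqrt\nu$. Since $\sqrt\xi$ is constant on cells,
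$$\|\sqrt\nu-\sqrt\omega\|_2^2\le2\|\sqrt\nu-\sqrt\xi\|_2^2\le2(\ln2)\,D(\xi\|\nu).$$
The last step is the standard bound of squared Hellinger distance by relative entropy. Finally, $4+2\ln k\le6\ell$. ∎

*Proof of Proposition 4.1.* Choose a stochastic matrix $\Phi\in\mathcal A$ that maximizes $\kappa(\Phi)-\varepsilon H(\Phi)$. Define
$$e=\{(x,x'):\Phi_x=\Phi_{x'}\}.$$
This is a parabolic, because $\|\Phi_x-\Phi_{x'}\|_2^2$ is determined by $r(x,x')$.

*Step 1: the blocks are small.* Comparison with the identity matrix gives $\varepsilon H(\Phi)\le\kappa(\Phi)\le\ell$. The matrix $\Phi$ is doubly stochastic, and each row occurs $n_e$ times. So all its entries are at most $1/n_e$, and
$$\log n_e\le H(\Phi)\le\ell/\varepsilon.$$

*Step 2: one observation.* Let $X$ have an arbitrary law $\mu$. Given $X$, draw $Y$ from $\Phi_X$. Put $\nu=\mu\Phi$, $W=\rho(\gamma,X)$ and $\bar Y=r(\gamma,Y)$. We claim that
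$$I(X;Y\mid\gamma,W)\le7\varepsilon\ell\,I(X;Y).\tag{3}$$

By (C), the law of $\bar Y$ given $(\gamma,X)$ is determined by $r(\gamma,X)$. It does not change when $X$ moves within its block, so by (1) it is determined by $W$. Hence
$$I(X;\bar Y\mid\gamma)=I(W;\bar Y\mid\gamma)\le I(W;Y\mid\gamma).$$
The chain rule now gives
$$\begin{aligned}I(X;Y\mid\gamma,W)&=I(X;Y)-I(W;Y\mid\gamma)\\&\le I(X;Y)-I(X;\bar Y\mid\gamma)\\&=I(X;Y\mid\gamma,\bar Y)=\kappa(\nu)-\kappa(\Phi).\end{aligned}$$

Let $a$ be any point. Apply Lemma 4.2, then the maximality of $\Phi$, then Lemma 4.3 with $\xi=\Phi_a$:
$$\begin{aligned}\kappa(\nu)-\kappa(\Phi)&\le\kappa(\nu P_a)-\kappa(\Phi)\\&\le\varepsilon\big(H(\nu P_a)-H(\Phi)\big)\\&\le\varepsilon\big(H(\nu)-H(\Phi)+6\ell\,D(\Phi_a\|\nu)\big).\end{aligned}$$
Average over $a$ with law $\mu$. Both $H(\nu)-H(\Phi)$ and $\sum_a\mu(a)D(\Phi_a\|\nu)$ equal $I(X;Y)$. This proves (3).

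*Step 3: many observations.* Given $X$, draw $Y_1,\dots,Y_m$ independently from $\Phi_X$. Conditioning on $Y_1,\dots,Y_{j-1}$ changes the law of $X$, but it preserves the other assumptions of Step 2 for the pair $(X,Y_j)$. Apply (3) under each such conditioning and sum over $j$:
$$I(X;Y_1,\dots,Y_m\mid\gamma,W)\le7\varepsilon\ell\,I(X;Y_1,\dots,Y_m)\le7\varepsilon\ell\,H(Xe).$$
The last inequality holds because the observations depend on $X$ only through $Xe$.

The left side is at least $H(Xe\mid\gamma,W)-H(Xe\mid Y_1,\dots,Y_m)$. Distinct blocks have distinct rows of $\Phi$. By the law of large numbers, the subtracted term therefore tends to $0$ as $m\to\infty$. ∎

## 5. A heat-flow inequality

**Proposition 5.1.** *Let $\pi$ be a random equitable partition whose cells have size at most $K$. Let $R$ be a symmetric union of colours. Suppose that the two points of each pair in $R$ lie in a common cell with probability at least $p$. Then the size $N$ of a connected component of $R$ satisfies*
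$$p\log N\le\log K.$$

*Proof.* Let $d$ be the valency of $R$, and put $L=A_R-d\,\mathrm{Id}$. Define $\psi(a,b)=(a-b)(\log a-\log b)$, with $\psi(0,0)=0$. This function is nonnegative and convex on the cone $(0,\infty)^2\cup\{(0,0)\}$.

For a distribution $\mu$, put $\mu_t=\mu\exp(tL)$. When $t>0$, the distribution $\mu_t$ is either positive or identically zero on each component. Differentiation gives
$$\frac d{dt}H(\mu_t)=\mathcal E(\mu_t),\qquad\text{where }\ \mathcal E(\nu)=\frac12\sum_{(y,z)\in R}\psi(\nu(y),\nu(z)).$$

Take $\mu$ to be a point mass, and write $P=P_\pi$. Since $P$ commutes with $L$, the same formula applies to $\mu_tP=(\mu P)_t$.

For two distinct cells $C,C'$, the relation $R\cap(C\times C')$ is biregular. By Jensen's inequality, its contribution to $\mathcal E(\mu_tP)$ is at most its contribution to $\mathcal E(\mu_t)$. Pairs inside a cell contribute nothing to $\mathcal E(\mu_tP)$. Averaging over $\pi$, we obtain
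$$\mathbb E\,\mathcal E(\mu_tP)\le(1-p)\,\mathcal E(\mu_t).$$

Integrate over $0<t<\infty$. The limit $\mu_\infty$ is uniform on a component, so
$$\mathbb E\big[H(\mu_\infty P)-H(\mu P)\big]\le(1-p)\log N.$$
Averaging over cells cannot decrease entropy, so $H(\mu_\infty P)\ge\log N$. Also $H(\mu P)\le\log K$. The result follows. ∎

## 6. Proofs of Theorems A and D and Corollary B

*Proof of Theorem A.* Apply Proposition 4.1 with $\varepsilon=1/(224\ell^2)$. It gives a parabolic $e$ with $\log n_e\le224\ell^3$. If $X$ takes values in at most $k^2$ blocks, then $H(Xe)\le2\ell$. Hence $e$ is $\frac1{16}$-resolved. By Proposition 3.1, $\mathcal X$ is schurian and separable modulo $\tilde e=e[1/2]$.

The level sets of $x\mapsto\rho(x,\gamma)$ form a random equitable partition with cells of size at most $kn_e$. Apply Proposition 5.1 to the pairs generating $\tilde e$:
$$\log n_{\tilde e}\le2\log(kn_e)\le2\ell+448\ell^3\le450\ell^3.\qquad∎$$

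*Proof of Corollary B.* (1) Block sizes divide $n$. Under either hypothesis, the parabolics $e$ and $\tilde e$ in the preceding proof are therefore both equality. So $\mathcal X$ is schurian and separable. Since $e[1/2]$ is equality, any two distinct points are distinguished by more than $n/2$ points.

By Lemma 3.2, there are $a,b$ with $\mathbb E\,\beta(\gamma;a,b)\le1/16$. Let $h$ be an automorphism fixing $a$ and $b$. Lemma 3.3, with $g$ the identity, shows that at most $n\beta(x;a,b)$ points distinguish $x$ from $hx$. Thus $hx=x$ whenever $\beta(x;a,b)\le1/2$. By Markov's inequality, $h$ fixes at least $7n/8$ points. A fixed point never distinguishes $y$ from $hy$, so $hy=y$ for all $y$.

(2) We may assume $n\ge2K$. Fewer than $n/(2K)$ colours have valency above $2K$, so more than $n/(2K)$ colours have valency at most $2K$. By primitivity, their union is a connected graph. Its closed neighbourhoods have more than $n/(2K)$ points. The closed neighbourhoods of every third vertex of a geodesic are disjoint, so the diameter is less than $6K$.

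Since $n_{r(x,z)}\le n_{r(x,y)}n_{r(y,z)}$, all valencies are at most $(2K)^{6K}$. Now apply (1). ∎

*Proof of Theorem D.* Let $s$ be the colour of a pair attaining $c$. The relation $R=s\cup s^*$ is connected. Proposition 5.1, applied to the partition into cells $[x]_\gamma$, gives $(c/n)\log n\le\log k$.

If $k\le n/2$, a random point therefore distinguishes a given pair with probability at least $1/\log n$. By the union bound, some set of at most $\lceil2\ln n\log n\rceil$ points distinguishes every pair. Such a set is a base for the automorphism group. This last step is Babai's standard argument; see [SW]. ∎

## 7. Two-valenced schemes

In this section all valencies are $1$ or $k$. The thin colours form a group $T$ under composition, the *thin radical*. For $t\in T$, we regard $xt$ as a point. Then $r(a,xt)=r(a,x)t$, and the sets $xT$ partition $\Omega$. Put
$$m=n/|T|,\qquad p(x,x')=\Pr[r(\gamma,x)=r(\gamma,x')].$$

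**Lemma 7.1.** *For $x\ne x'$, the number $p=p(x,x')$ satisfies*
$$p(1-p)\le k(k-1)/m.$$

The proof uses the matrix $M=\sum_sn_s^{-1}A_s\otimes A_s$. For symmetric pseudocyclic schemes, $M$ corresponds to a known strongly regular graph of Latin square type [BCN, §2.2]. Our estimate follows Hoffman's argument about a vertex outside a large clique in a graph with bounded least eigenvalue.

*Proof.* We first show that $M$ is positive semidefinite. The matrices $B_s=A_s/\sqrt{nn_s}$ form an orthonormal basis of the $*$-algebra $\mathbb C\mathcal A$ for the trace inner product. The sum $\sum_sB_s\otimes\overline{B_s}=M/n$ does not depend on the choice of orthonormal basis.

In each simple component, say of degree $d$, choose matrix units $E_{ij}$ with $E_{ij}^*=E_{ji}$. They are orthogonal and have equal norms. So $M$ is a positive combination of matrices $Q=\sum_{i,j}E_{ij}\otimes\overline{E_{ij}}$. Each $Q$ is Hermitian and satisfies $Q^2=dQ$, and is therefore positive semidefinite.

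Thus $M$ is the Gram matrix of real unit vectors $v_{yy'}$ indexed by $\Omega^2$. Let $C=\{a:r(a,x)=r(a,x')\}$. For $a\in C$, the colour $r(a,x)$ is not thin. Hence
$$\langle v_{aa},v_{xx'}\rangle=\frac{1_C(a)}k,\qquad\langle v_{aa},v_{bb}\rangle=\frac1k+\Big(1-\frac1k\Big)1_{aT}(b).$$

Put $v=\sum_a(1_C(a)-p)v_{aa}$. The coefficients have sum $0$ and sum of squares $q=np(1-p)$. Therefore
$$\langle v,v_{xx'}\rangle=q/k,\qquad\|v\|^2\le(1-1/k)\,|T|\,q.$$
The Cauchy–Schwarz inequality gives $q\le k(k-1)|T|$. ∎

*Proof of Theorem C.* Assume $m\ge8k^4$, and put $\eta=1/(8k^2)$. Lemma 7.1 gives $p(1-p)\le\eta(1-1/k)<\eta(1-\eta)$. So for all $x,x'$,
$$p(x,x')<\eta\quad\text{or}\quad p(x,x')>1-\eta.\tag{4}$$

*Step 1: the pairs of the second kind form a subgroup of $T$.* Let $U$ be the set of pairs with $p(x,x')>1-\eta$. It is a reflexive, symmetric union of colours. It is transitive by (4), because $1-2\eta>\eta$. Since
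$$\sum_{x'}p(x,x')=\mathbb E\,|[x]_\gamma|\le k,$$
we have $n_U\le k/(1-\eta)<k+1$. So $U$ contains only thin colours, and we regard it as a subgroup of $T$.

For $t\in T$ we have $p(x,xt)=\sum_{s:\,st=s}n_s/n$. For any fixed point $a$, this is also the probability that $r(a,\gamma t)=r(a,\gamma)$.

*Step 2: $sU=Us=s$ for every non-thin colour $s$.* Let $(a,b)\in s$. If $x\notin aT$, the cells $[x]_a$ and $[b]_a$ both have size $k$, and the colour $r(x,b)$ is biregular between them. Its two degrees are therefore equal:
$$|[x]_a\cap[x]_b|=|[b]_a\cap[b]_x|.\tag{5}$$

For a uniformly random $x$, consider the three conditions
$$x\notin aT,\qquad xU\subseteq[x]_a\cap[x]_b,\qquad[b]_a\cap[b]_x\subseteq bU.$$
They fail with probabilities at most $1/m$, $2k\eta$ and $k\eta$, respectively. The second bound uses the end of Step 1, and the third uses (4). The sum is less than $1$, so some $x$ satisfies all three conditions.

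For this $x$, equation (5) forces $[b]_a\cap[b]_x=bU$. Thus $bU\subseteq[b]_a$, which means $sU=s$. Applying this to $s^*$ and transposing gives $Us=s$.

Conversely, if $t\in T$ satisfies $st=s$ for all non-thin $s$, then $p(x,xt)\ge1-1/m>\eta$, so $t\in U$. Hence $U$ is the kernel of the action of $T$ on the non-thin colours, and is normal in $T$.

Take $e=U$. Then $\rho(x,y)=\{r(x,y)\}$ if $r(x,y)$ is not thin, and $\rho(x,y)=tU=Ut$ if $r(x,y)=t\in T$. In both cases, $\rho(x,y)$ is the quotient colour of $(xU,yU)$.

*Step 3: the quotient.* Let $x'\notin xU$. By Step 2, the equalities $\rho(y,x)=\rho(y,x')$ and $\rho(x,y)=\rho(x',y)$ are equivalent, and they imply $r(y,x)=r(y,x')$. So they hold for fewer than $\eta n$ points $y$.

Let $X$ take values in at most $k^2$ blocks. Let $J$ count those among these blocks $x'U\ne XU$ for which $\rho(\gamma,x')=\rho(\gamma,X)$. Then
$$H\big(XU\mid\gamma,\rho(\gamma,X)\big)\le\mathbb E\log(1+J)\le\mathbb EJ\le(k^2-1)\eta=\tfrac18-\eta.$$
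So $U$ is $(\frac18-\eta)$-resolved. The preceding paragraph and Step 2 also show that $U[8\eta]=U$. By Proposition 3.1, $\mathcal X$ is schurian and separable modulo $U$.

*Step 4: lifting.* Let $(a',z')$ in $\mathcal X'$ match $(a,z)$, and let $\theta$ be the isomorphism of quotients given by Step 3. Choose a representative $x$ of each class $xT$, together with a point $x'\in\theta(xU)$. Among these choices include $(a,a')$, and also $(z,z')$ if $z\notin aT$. Define
$$g(xt)=x't\qquad(t\in T).$$

Since $\theta$ preserves the quotient colour $tU$, we have $g(y)\in\theta(yU)$ for all $y$. By construction, $g$ preserves thin colours. It preserves the other colours because each of them forms a quotient colour by itself. So $g$ is an isomorphism.

We have $ga=a'$. We also have $gz=z'$: either this was one of our choices, or $z=at$ and $z'=a't$ for some $t\in T$. Hence $\mathcal X$ is schurian and separable.

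*Step 5: equivalenced schemes.* Now $T$ and $U$ are trivial and $m=n$. Let an automorphism $h$ fix two distinct points $a,b$. By (4) and (5), a proportion at least $1-1/n-k\eta>\eta$ of the points $x$ satisfy $[x]_a\cap[x]_b=\{x\}$. All these points are fixed by $h$. So $p(y,hy)>\eta$ for every $y$, and (4) gives $(y,hy)\in U$. Thus $h$ is the identity.

The automorphism group is transitive, its point stabilizers have orbits of size $k\ge2$, and its two-point stabilizers are trivial. It is therefore a Frobenius group. ∎

## 8. What remains open

We do not know whether $f(k)$ can be replaced by a polynomial, even for primitive schemes. Theorem A realizes the algebraic isomorphisms of the quotient that come from $\mathcal X$. It does not assert that the quotient is separable as an abstract scheme.

The best exponent in Theorem C lies between $2$ and $4$. For pseudocyclic schemes, the cubic bounds of [CP1, P] remain stronger than ours. The results of [MP2, HKP] also cover some schemes of small index to which Theorem C does not apply.

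## References

[BCCT] J. Bennett, A. Carbery, M. Christ, T. Tao, *The Brascamp–Lieb inequalities: finiteness, structure and extremals*, Geom. Funct. Anal. 17 (2008).

[BCN] A. E. Brouwer, A. M. Cohen, A. Neumaier, *Distance-Regular Graphs*, Springer, 1989.

[BJ] J. Bennett, E. Jeong, *Fourier duality in the Brascamp–Lieb inequality*, arXiv:2011.13762.

[BLR] M. Blum, M. Luby, R. Rubinfeld, *Self-testing/correcting with applications to numerical problems*, J. Comput. System Sci. 47 (1993).

[CHPV] G. Chen, J. He, I. Ponomarenko, A. Vasil'ev, *A characterization of exceptional pseudocyclic association schemes by multidimensional intersection numbers*, arXiv:2008.04006.

[CLL] E. Carlen, E. Lieb, M. Loss, *A sharp analog of Young's inequality on $S^N$ and related entropy inequalities*, J. Geom. Anal. 14 (2004).

[CP1] G. Chen, I. Ponomarenko, *Coherent configurations associated with TI-subgroups*, J. Algebra 488 (2017).

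[CP2] G. Chen, I. Ponomarenko, *Coherent Configurations*, Central China Normal University Press, 2019.

[GGMT] W. T. Gowers, B. Green, F. Manners, T. Tao, *On a conjecture of Marton*, Ann. of Math. 201 (2025).

[HKP] M. Hirasaka, K. Kim, I. Ponomarenko, *Two-valenced association schemes and the Desargues theorem*, arXiv:1811.12218.

[Mo] B. Moon, *Every 4-equivalenced association scheme is Frobenius*, arXiv:1712.09761.

[MP1] M. Muzychuk, I. Ponomarenko, *On pseudocyclic association schemes*, Ars Math. Contemp. 5 (2012), 1–25.

[MP2] M. Muzychuk, I. Ponomarenko, *On quasi-thin association schemes*, arXiv:1010.4450.

[P] I. Ponomarenko, *On the separability of cyclotomic schemes over finite field*, arXiv:2006.13592.

[SW] X. Sun, J. Wilmes, *Structure and automorphisms of primitive coherent configurations*, arXiv:1510.02195.

[W] B. Weisfeiler (ed.), *On Construction and Identification of Graphs*, Lecture Notes in Math. 558, Springer, 1976.
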